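\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\bkk}{{\bar{\mathsf{k}}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\hG}{\widehat{\Gamma}}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Am}{Am}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eu}{Eu}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
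\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{A rationality criterion for Mukai fourfolds of genus 9}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Mukai fourfold of genus $9$ lies on four singular hyperplane sections of $\LGr(3,6)$, and each of them determines a conic. We prove that over a field of characteristic zero such a fourfold is rational if and only if it has a rational point and one of the four conics has a point over its field of definition. This settles the case left open in the rationality theorem of Kuznetsov and Prokhorov. Some of the irrational fourfolds are stably rational. To treat them we extract a Brauer class from the Stokes filtration of the quantum connection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\sf Mukai variety} of genus $g=7,8,9,10$ over a field $\kk$ of characteristic zero is a $\kk$-form of a smooth transverse linear section of $\mathrm{OGr}_+(5,10)$, $\mathrm{Gr}(2,6)$, $\LGr(3,6)$, or the adjoint variety of $\mathrm{G}_2$, respectively. Kuznetsov and Prokhorov \cite[Theorem~1.2]{KP} proved that in dimension $n\ge4$ such a variety is $\kk$-rational as soon as it has a $\kk$-point, with the possible exception of $(g,n)=(9,4)$. In that case they showed that a point gives unirationality and that a point together with a curve of odd degree gives rationality, and they expected a point alone to be insufficient.

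Our goal is a necessary and sufficient condition in this remaining case. Let $X$ be a Mukai fourfold of genus $9$ with $X(\kk)\ne\varnothing$. It is the base locus of a pencil of hyperplane sections of $\LGr(3,6)$ defined over $\kk$. Over $\bkk$ this pencil has exactly four singular members. Each has a single node $[U]$ and determines a smooth conic in the plane $\PP(U)$, see \cite{IR,Han} and \S\ref{ss:conics}. We call these the {\sf four conics} of $X$. The field of definition of a conic is that of the corresponding member of the pencil.

\begin{theorem}\label{thm:main}
Let $X$ be a Mukai fourfold of genus $9$ over a field $\kk$ of characteristic zero. The following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is $\kk$-rational;
\item[(ii)] $X(\kk)\ne\varnothing$, and at least one of the four conics of $X$ has a point over its field of definition.
\end{enumerate}
\end{theorem}

Together with \cite[Theorem~1.2]{KP}, this decides the rationality of every Mukai variety of genus $g\ge7$ and dimension $n\ge4$ in characteristic zero.

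In \S\ref{sec:geometry} we transform $X$ into a quadric bundle over $\PP^1$ whose generic fiber is a Pfister neighbor. The implication (ii)$\implies$(i) is Proposition~\ref{prop:rational}. If $X$ has a point but (ii) fails, then by Proposition~\ref{prop:dichotomy} either unramified cohomology shows that $X$ is not stably rational, or $X$ is birational to a fourfold covered by the next theorem.

\begin{theorem}\label{thm:norm}
Let $D$ be a quaternion division algebra over $\kk$ and let $P\in\kk[t]$ be an irreducible cubic polynomial. The fourfold $\{(x,t)\in D\times\mathbb{A}^1\mid \Nrd(x)=P(t)\}$ is not $\kk$-rational.
\end{theorem}

The second alternative is the heart of the problem. The Mukai fourfolds in question are stably rational, like the surfaces of \cite{BCSS}, so no stable birational invariant can detect their irrationality. We prove this in Appendix~\ref{sec:stable} and give an explicit example over~$\QQ$.

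Theorem~\ref{thm:norm} is proved in \S\S\ref{sec:stokes}--\ref{sec:norm}. We follow the strategy of the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blowup theorem \cite{Ir23}. Formal atoms do not see Brauer classes. We therefore realize atoms inside the Grothendieck group, using Stokes filtrations and the $\hG$-integral structure \cite{Ir09,GGI,SS}. The compatibility of Stokes filtrations with Orlov's decomposition of a blowup is predicted in \cite{SS,Ir20,Ir23}. It is treated in \cite{Ir20} for toric blowups, in \cite{MX} for blowups of points, and in \cite{ShSh} for extremal quantum cohomology. We need it only in codimension two and include a proof in \S\ref{sec:blowup}. The idea of transporting integrality along a weak factorization appears, for transcendental lattices, in \cite{Gue}.

In \S\ref{sec:surfaces} we attach to a fourfold a class in $\Br(\kk)$. Roughly, it is the sum of the corestrictions of the Brauer classes of those atoms whose degree is divisible by $3$. We check that surfaces contribute nothing to it. Our list of atoms of surfaces is a numerical counterpart of the categorical results of \cite{AB,ESS}. In \S\ref{sec:norm} we show that if the fourfold of Theorem~\ref{thm:norm} were rational, its class would be $[D]\neq0$.

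The rationality of Mukai varieties of genus $6$ is not addressed here.

\section{Fourfolds of genus 9 and quadric bundles}\label{sec:geometry}

In this section $X$ is a Mukai fourfold of genus $9$ with $X(\kk)\ne\varnothing$. It is $\kk$-unirational by \cite{KP}, so its $\kk$-points are dense. We reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:norm}.

\subsection{The four conics}\label{ss:conics}

The variety $\LGr(3,6)\subset\PP^{13}$ is the closure of the set of points $(1:M:M^\#:\det M)$, where $M$ is a symmetric $3\times3$ matrix and $M^\#$ is its adjugate. A hyperplane section has an equation
\begin{equation}\label{eq:hyperplane}
c+\tr(BM)+\tr(AM^\#)+d\det M=0
\end{equation}
with $A,B$ symmetric. We recall from \cite[\S2]{IR} that the dual variety is a quartic hypersurface. Its smooth points correspond to sections with a single node, and its singular points to sections with non-isolated singularities. For $d=0$, that is, for hyperplanes through $x_0=(0:0:0:1)$, its equation is
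\[
G=(\tr AB)^2-4\tr(A^\#B^\#)+4c\det A .
\]
If $A=\mathrm{diag}(a_1,a_2,a_3)$ is nondegenerate, completing squares gives an isometry
\begin{equation}\label{eq:squares}
\tr(AM^\#)+w\tr(BM)+cw^2\ \cong\ \langle1,-1\rangle\perp(-\det A)\bigl(n_A\perp\langle-G\rangle\bigr).
\end{equation}
Here $n_A=\langle1,a_2a_3,a_1a_3,a_1a_2\rangle$ is the norm form of the quaternion algebra of the conic $A$, and the first six entries on the right make up the form $\tr(AM^\#)$.

If a section has a node, we move the node to $M=0$ over the field of definition. Then $c=0$, $B=0$, $\det A\neq0$, and $A$ is the conic of the introduction. By \eqref{eq:squares} its isomorphism class is determined by the tangent cone at the node. If instead we move the node to $x_0$, the equation becomes $c+\tr(BM)=0$ and the conic is $B$.

\begin{lemma}\label{lem:pencil}
The fourfold $X$ is the base locus of a pencil of sections \eqref{eq:hyperplane} defined over $\kk$, which meets the dual quartic transversely. One can choose coordinates so that $x_0\in X$ and $\det A\ne0$ for the four singular members.
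\end{lemma}

\begin{proof}
By \cite[Theorems~4.4 and~4.9]{KP} and their proofs, $X$ is the birational image of an integral intersection $X^+\subset\PP^6_\kk$ of two quadrics containing a Veronese surface, under the map given by the cubics singular along this surface. The surface is defined over $\kk$, and a form of $\PP^2$ on which $\cO(2)$ is defined is trivial. So in suitable coordinates the map is $(w:M)\mapsto(w^3:w^2M:wM^\#:\det M)$, and $X$ is a linear section over $\kk$.

The singular locus of a member of the pencil is disjoint from the smooth ample divisor $X$, so it is finite. Hence the pencil meets the quartic at smooth points. By biduality the tangent hyperplane at such a point is given by the node. As the node is not on $X$, the intersection is transverse.

Let $\Sigma$ be a nodal member. The differential of its equation at $[U]\in\Sigma$ is an element of $S^2U$, and its determinant is a section of $\cO_\Sigma(1)$. This section vanishes at the node. It is not identically zero, because its leading term at the node is an irreducible cubic, which is not divisible by the equation of the tangent cone. The divisor $X\in|\cO_\Sigma(1)|$ does not pass through the node, so the section is nonzero at a general $\kk$-point of $X$. We move such a point to $x_0$, where the differential of \eqref{eq:hyperplane} is $A$.
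\end{proof}

Now $d=0$, and $A,B,c$ depend linearly on a coordinate $t$ on the pencil. We choose $t$ so that $G\det A$ does not vanish at infinity. Thus $G(t)$ is a separable quartic. The four conics define a quaternion class
\[
\alpha\in\Br(L),\qquad L=\kk[t]/(G).
\]
Condition (ii) of Theorem~\ref{thm:main} says that $\alpha$ vanishes on one of the field factors of $L$.

\subsection{The quadric bundle}

Let $\varepsilon=[A(t)]\cup(G(t))\in H^3(\kk(t),\ZZ/2)$ be the symbol of the Pfister form $n_{A(t)}\otimes\langle1,-G(t)\rangle$.

\begin{proposition}\label{prop:bundle}
The field $\kk(X)$ is the function field of the quadric $n_{A(t)}\perp\langle-G(t)\rangle$ over $\kk(t)$. The class $\varepsilon$ has residue $\alpha$ at the zeros of $G$ and is unramified elsewhere on $\PP^1$. Its value at some $t_0\in\kk$ with $G(t_0)\neq0$ is zero.
\end{proposition}

\begin{proof}
The fourfold $X^+$ is the base locus of the pencil of quadrics $q_t$ on the left side of \eqref{eq:squares}. Fix a smooth point $y\in X^+(\kk)$. For a general $y'\in X^+$ the line $yy'$ lies on exactly one quadric $q_t$. Conversely, a general line on $q_t$ through $y$ meets $X^+$ in exactly one more point. The lines on $q_t$ through $y$ form the quadric obtained by splitting off a hyperbolic plane, so the first claim follows from \eqref{eq:squares} and Witt cancellation. Density of $\kk$-points gives $t_0$.

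The residue at the zeros of $G$ is $\alpha$ by Lemma~\ref{lem:pencil}. At a zero of $\det A$ we diagonalize $A$ over the completed local ring, with $a_1$ in the maximal ideal. Then $G$ is a unit and
\[
G\equiv(a_2b_{22}-a_3b_{33})^2+4a_2a_3b_{23}^2 \pmod{a_1}.
\]
By Hensel's lemma $\langle1,a_2a_3\rangle$ represents $G$, so $\varepsilon$ vanishes over the completion.
\end{proof}

By Faddeev's exact sequence \cite[\S6.9]{GS} we have $\cor_{L/\kk}\alpha=0$, and $\varepsilon$ is determined by its residues and its value at $t_0$.

\begin{corollary}\label{cor:norm}
Let $D$ be a quaternion algebra over $\kk$ and let $G_1$ be a divisor of $G$ of even degree. If $\alpha=[D]$ at the zeros of $G_1$ and $\alpha=0$ at the other zeros of $G$, then $X$ is birational to the fourfold $\Nrd(x)=G_1(t)/G_1(t_0)$.
\end{corollary}

\begin{proof}
We have $\varepsilon=[D]\cup(G_1(t)/G_1(t_0))$. A $3$-fold Pfister form is determined by its symbol \cite[\S33]{KMRT}, and all its $5$-dimensional neighbors have the same function field \cite{AO}.
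\end{proof}

\subsection{Implications for rationality}

\begin{proposition}\label{prop:rational}
If $\alpha$ vanishes on a factor of $L$, then $X$ is $\kk$-rational.
\end{proposition}

\begin{proof}
If the factor has degree $4$, Corollary~\ref{cor:norm} applies with $G_1=1$. If it has degree $2$, then on the complementary quadratic algebra $\alpha$ has trivial corestriction. So it comes from a quaternion algebra over $\kk$ by Albert's theorem \cite[(2.22)]{KMRT}, and the corollary applies with $\deg G_1=2$. In both cases $X$ is birational to a quadric with a smooth $\kk$-point.

If the factor has degree $1$ or $3$, then $\alpha$ vanishes on a factor of degree $1$, because $\cor\alpha=0$. We move the node of the corresponding member to $x_0$. Its equation becomes $c_0+\tr(B_0M)=0$, and there is a nonzero $v\in\kk^3$ with $v^TB_0v=0$. Any other member has $d\neq0$. Hence $X$ is birational to the cubic hypersurface
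\[
\{d\det M+w\tr(AM^\#)+w^2\tr(BM)+cw^3=0\}\subset\{c_0w+\tr(B_0M)=0\}=\PP^5 .
\]
The point $(0:vv^T)$ is singular on it. Its multiplicity is exactly $2$, since the quadratic part of $\det M$ at $vv^T$ has rank $3$ and so vanishes on no hyperplane. Projection from this point is birational.
\end{proof}

The unramified class in the next proof is of the type introduced in \cite{CTO}; see \cite{CPS} for related quadric bundles over a line.

\begin{proposition}\label{prop:dichotomy}
Suppose that $\alpha$ is nonzero on every factor of $L$.
\begin{enumerate}
\item[(a)] Suppose that $L=\kk\times L_3$, where $L_3$ is a field whose Galois closure splits $\alpha|_{L_3}$. Then $X$ is birational to a fourfold as in Theorem~\textup{\ref{thm:norm}}, with $D$ split by $\kk(\sqrt{\operatorname{disc}P})$.
\item[(b)] In all other cases $X$ is not stably $\kk$-rational.
\end{enumerate}
\end{proposition}

\begin{proof}
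(a) Write $\alpha=([D],\alpha_3)$, so that $[D]=\cor\alpha_3$. The Galois closure $L'$ has degree $6$, and $[D]_{L_3}-\alpha_3$ is the corestriction from $L'$ of a conjugate of $(\alpha_3)_{L'}=0$. We apply Corollary~\ref{cor:norm} with $G_1=G$ and move the rational root of $G$ to infinity. The field $L'$ splits $D$ and has odd degree over $\kk(\sqrt{\operatorname{disc}P})$, so the latter splits $D$.

(b) First let $L=L_1\times L_2$ with $L_i$ \'etale of degree $2$, and write $\alpha=(\alpha_1,\alpha_2)$. Put $\beta=\cor\alpha_1=\cor\alpha_2$. On each factor of $L_i$ the class $\alpha_i$ differs from $0$ and from $\beta$, because $\beta-\alpha_i$ is the conjugate of $\alpha_i$. By Amitsur's theorem it stays nonzero over the function field of a Severi--Brauer variety of $\beta$. So we may assume that $\beta=0$.

By Faddeev's sequence there is a class $\eta\in H^3(\kk(t),\ZZ/2)$ whose only residue is $\alpha_1$. The only residue of $\eta+\varepsilon$ is $\alpha_2$. These two classes have the same image in $H^3(\kk(X),\ZZ/2)$, and at each point of $\PP^1$ one of them is unramified. Hence this image is unramified over $\kk$. If $X$ were stably rational, it would come from $H^3(\kk,\ZZ/2)$. The kernel of the restriction from $\kk(t)$ to $\kk(X)$ is $\{0,\varepsilon\}$ by Arason's theorem \cite{Ara}. So $\eta$ or $\eta+\varepsilon$ would be constant, whereas both are ramified.

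Next let $L$ be a field. After an extension of $\kk$ of odd degree its Galois group is a $2$-group, $L$ is still a field, and $\alpha\ne0$. Then $L$ contains a quadratic extension $K$ of $\kk$. We have $L\otimes K\cong L\times L$ as $L$-algebras, so the first case applies to $X_K$.

It remains to consider $L=\kk\times L_3$ with $L_3$ a field. The algebra $L\otimes L_3$ has two factors equal to $L_3$, and its other factors are isomorphic to the Galois closure of $L_3$. Unless we are in case (a), $\alpha$ is nonzero on all of them, so the first case applies to $X_{L_3}$.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:rational} and~\ref{prop:dichotomy} and Theorem~\ref{thm:norm}.

\section{Stokes flags and atoms}\label{sec:stokes}

In Theorem~\ref{thm:norm} we may assume that $\kk$ is finitely generated. So in \S\S\ref{sec:stokes}--\ref{sec:norm} we fix an embedding $\bkk\subset\CC$. A variety is a smooth projective $\kk$-scheme, not necessarily geometrically connected.

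\subsection{Admissible subspaces}\label{ss:admissible}

For a variety $Y$ put $H(Y)=H^*(Y(\CC),\CC)$, and let $\Lambda(Y)\subset H(Y)$ be the image of $K_0(Y_\bkk)$ under the Chern character. We denote a sheaf and its class by the same symbol. The group $\Gal=\Gal(\bkk/\kk)$ acts on $\Lambda(Y)$, and $T(Y)=\Lambda(Y)^{\Gal}\otimes\CC$ is the span of the classes of cycles defined over $\kk$. The Euler form extends to $H(Y)$ as
\[
\chi(v,w)=\int_Y (i^{\deg}v)\cup w\cup\mathrm{td}(Y).
\]
A linear map $H(Y)\to H(Y')$ is {\sf algebraic} if it is induced by a Fourier--Mukai kernel in $K_0(Y\times Y')$. The two adjoints of an algebraic map are algebraic.

For $U\subset H(Y)$ put $U^\perp=\{v\mid\chi(U,v)=0\}$ and ${}^\perp U=\{v\mid\chi(v,U)=0\}$. We call $U$ {\sf admissible} if $H(Y)=U\oplus U^\perp$ and the projection to $U$ is algebraic. Taking adjoints, the same then holds for ${}^\perp U$. Two admissible subspaces, possibly of different varieties, are {\sf isomorphic} if there are algebraic maps inducing mutually inverse isometries between them. As for admissible subcategories, orthogonals and semiorthogonal sums of admissible subspaces are admissible.

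The {\sf pieces} of a flag $0=F_0\subset\dots\subset F_m=H(Y)$ are the spaces $F_j\cap{}^\perp F_{j-1}$. The flag is admissible if all $F_j$ are. Suppose that $H(Y)=\bigoplus H_j$ is a semiorthogonal sum of admissible subspaces. Then, for any ordering of the summands, the partial sums form an admissible flag whose pieces are isomorphic to the $H_j$. Indeed, the orthogonal projection of $H_j$ to the corresponding piece is an isometry, because the Gram matrix is block triangular.

\subsection{The quantum connection}\label{ss:connection}

Write an even class as $\tau=\tau_2+\tau'$, where $\tau_2$ is its component of degree $2$. For even $v$, the entries of the big quantum multiplication $v\star_\tau$ on $H(Y)$ are series in the exponentials $e^{\tau_2\cdot d}$ and the coordinates of $\tau'$. Let $\cD(Y)$ be the interior of the set where they converge absolutely. We call $Y$ {\sf convergent} if $\cD(Y)\ne\varnothing$. Then $\cD(Y)$ and $\cD(Y)\cap T(Y)$ are nonempty and contractible: scaling $\tau'$ retracts them to convex sets. For $\tau\in T(Y)$ the space $T(Y)$ is a subalgebra, since virtual classes are algebraic and Galois equivariant.

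Let $\Eu$ be the Euler field and let $\mu=\frac12(\deg-\dim Y)$. The flat sections of the quantum connection
\[
\nabla_v=\partial_v+z^{-1}v\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star_\tau+\mu
\]
are
\[
s(v)=L(\tau,z)z^{-\mu}z^{c_1(Y)}\hat v,\qquad \hat v=\hG_Y\cup(2\pi i)^{\deg/2}v,\qquad v\in H(Y),
\]
where $L$ is the standard fundamental solution, equal to $e^{-\tau/z}$ up to quantum corrections. They satisfy \cite{Ir09,GGI}
\begin{equation}\label{eq:pairing}
\int_Y s(v)(\tau,e^{-\pi i}z)\cup s(w)(\tau,z)=(2\pi)^{\dim Y}\chi(v,w).
\end{equation}

For $\tau\in\cD(Y)$ and $\theta\in\mathbb R$ put
\[
h_v(\tau,\theta)=\lim_{r\to+0}r\log\|s(v)(\tau,re^{i\theta})\| .
\]
We apply Perron's theorem on asymptotically constant systems \cite[Ch.~X]{Har} in the variable $1/r$. For $v\neq0$ the limit exists and equals $-\mathrm{Re}(ue^{-i\theta})$ for an eigenvalue $u$ of $\Eu\star_\tau$. Moreover, the dimension of $\{v\mid h_v\le c\}$ is the number of eigenvalues with $-\mathrm{Re}(ue^{-i\theta})\le c$, counted with multiplicity. These subspaces form the {\sf Stokes flag} at $(\tau,\theta)$.

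The connection matrices are $O(1/|z|)$, so $h_v$ is locally Lipschitz in $(\tau,\theta)$, uniformly in $v$. Comparing dimensions, we see that \emph{the Stokes flag at any point is refined by the Stokes flags at all nearby points}. For $\tau\in T(Y)$ each eigenvalue of $\Eu\star_\tau$ occurs on the unital subalgebra $T(Y)$. So each graded quotient of the flag contains a nonzero class from $T(Y)$.

We will also use limits of Stokes flags. Let $p$ be the class of a nef divisor such that $ap+c_1(Y)$ is ample for $a\gg0$. Let $\tau^\circ$ be an even class, equal to zero unless $p$ is ample. To $x=(Q,\tau)$ we associate the parameter $\tau^\circ+\tau+p\log Q$. Then $Y$ is convergent if and only if the quantum product at this parameter converges absolutely for all small $x$. This follows from the dimension axiom: in a nonzero invariant with $n$ insertions $c_1\cdot d=O(n)$, and the number of insertions of degree at least $4$ is $O(\omega\cdot d+1)$ for $\omega$ ample.

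Let $s_0(v)(z)$ be defined like $s(v)(\tau^\circ,z)$, but using only curves with $p\cdot d=0$. Let $\vartheta$ be the derivation acting by $n$ on the terms of degree $n$ in $x$. Then
\begin{equation}\label{eq:M}
s(v)=M(x,z)\,Q^{-p/z}s_0(v),\qquad z\vartheta M=Mp-AM,\qquad M(0,z)=1,
\end{equation}
where $M$ is a power series in $x$ and $A=(p+\tau)\star$.

\begin{lemma}\label{lem:limit}
If $Y$ is convergent, then for every $\epsilon>0$ we have $\|M^{\pm1}\|\le2e^{\epsilon/|z|}$ for $x$ in a small polydisc. Hence the Stokes flags for small $x$ refine the {\sf limit flag} defined by the growth of $s_0$.
\end{lemma}

\begin{proof}
The homogeneous components satisfy $(nz+\ad p)M_n=-\sum_{a=1}^nA_aM_{n-a}$. If $(\ad p)^J=0$, then $\|(nz+\ad p)^{-1}\|\le C\max(1,|nz|^{-J})$. By induction, for $\epsilon<1$,
\[
\|M_n\|\le C_1^n\prod_{l\le n}\max(1,|lz|^{-J})=C_1^n\max_{l\le n}\,(l!\,|z|^l)^{-J}\le C_1^n(J/\epsilon)^{Jn}e^{\epsilon/|z|}.
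\]
The inverse satisfies a transposed equation of the same form.
\end{proof}

\subsection{Atoms}

Let $Y$ be convergent. Let $\cD^\circ\subset\cD(Y)\cap T(Y)$ be the connected open set on which $\Eu\star_\tau$ has the maximal number of distinct eigenvalues $u_1,\dots,u_m$. We call $(\tau,\theta)$ {\sf generic} if $\tau\in\cD^\circ$ and the numbers $\mathrm{Re}(u_je^{-i\theta})$ are distinct. For fixed $\theta$ this holds for a dense open set of $\tau$, since the Euler flow rescales the eigenvalues. The next lemma is a form of the usual mutation rule for Stokes data \cite{GGI,SS}.

\begin{lemma}\label{lem:walls}
If the Stokes flag at one generic pair is admissible, then so is the flag at every generic pair, and the collection of isomorphism classes of its pieces is the same.
\end{lemma}

\begin{proof}
Fix a generic pair and order the eigenvalues by decreasing $\mathrm{Re}(u_je^{-i\theta})$. Put
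\[
F_j=\{v\mid h_v(\theta)\le-\mathrm{Re}(u_je^{-i\theta})\},\qquad F^j=\{v\mid h_v(\theta-\pi)\le\mathrm{Re}(u_je^{-i\theta})\}.
\]
For $v\ne0$ the Phragm\'en--Lindel\"of principle says that $h_v''+h_v$ is a nonnegative measure, and integration by parts gives
\[
h_v(\theta)+h_v(\theta-\pi)=\int_{\theta-\pi}^\theta(h_v''+h_v)(\phi)\sin(\theta-\phi)\,d\phi\ \ge0 .
\]
Hence $F_j\cap F^{j+1}=0$, so $H(Y)$ is the direct sum of the spaces $H_j=F_j\cap F^j$. For nonzero $v\in H_j$ the integral vanishes. Therefore $h_v(\phi)=-\mathrm{Re}(u_je^{-i\phi})$ on the whole interval $[\theta-\pi,\theta]$. By \eqref{eq:pairing} we have $\chi(F^{j+1},F_j)=0$, so the $H_j$ are the pieces of $F_\bullet$.

The spaces $H_j$ are locally constant in $\tau$, and all flags with $\phi\in[\theta-\pi,\theta]$ consist of their partial sums. By \S\ref{ss:admissible}, if the flag at either end of this interval is admissible, then all these flags are, and the generic ones have pieces isomorphic to the $H_j$. We repeat this for the angles in $\theta+\pi\ZZ$ and use that $\cD^\circ$ is connected.
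\end{proof}

We call $Y$ {\sf good} if it is convergent and its generic Stokes flags are admissible. Their pieces are the {\sf atoms} of $Y$, and $\At(Y)$ is the formal sum of their isomorphism classes. The spectrum of a finite extension of $\kk$ is good and has one atom. Projective spaces are convergent \cite{Ir07} and satisfy Gamma conjecture II \cite{GGI}. So they are good, and all their atoms are isomorphic to that of $\operatorname{Spec}\kk$.

\subsection{Quadric bundles over curves}

Let $\pi\colon Y\to C$ be a flat quadric bundle of relative dimension $m\in\{1,3\}$ over a connected complex curve, with $Y$ smooth. Let $\xi$ be the relative hyperplane class. Put $N=\pi^*H(C)$ and $N(j)=e^{j\xi}N$. We take for $p$ the class of a fiber.

\begin{lemma}\label{lem:quadric}
If $m=1$, the limit flag at $\theta=0$ is $N\subset H(Y)$. If $m=3$, the limit flag at $\theta=-\pi/3$ is $N\oplus N(1)\subset N(2)^\perp\subset H(Y)$.
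\end{lemma}

\begin{proof}
Only curves in the fibers contribute, so the product is $H(C)$-linear. The ambient cohomology $\bigoplus_{j\le m}\xi^jN$ is a subring \cite[Corollary~2.5]{Ir11}, and modulo $H^{>0}(C)$ it is the quantum cohomology of a smooth fiber. So the eigenvalues of $c_1\star$ on it are $\pm2$ for $m=1$, and $0$ and the cube roots of $108$ for $m=3$. Each has multiplicity $\dim N$. Let $u_0$ be the positive one.

The orthogonal complement of the ambient part lies in $H^{m+1}(Y)$. For $m=3$ the operator $c_1\star$ vanishes on it for reasons of degree. For $m=1$ it is spanned by the differences $E-E'$ of components of singular fibers, and $c_1\star(E-E')=-2(E-E')$.

Let $Y$ have class $2\xi+\ell$ in a projective bundle with relation $\prod_{j=1}^{m+2}(\xi+e_j)=0$. Put $\delta=2$ for $m=1$ and $\delta=0$ for $m=3$. By the mirror theorem for projective bundles and quantum Lefschetz \cite{IK,CG}, the fiber part of $J=L^{-1}1$ is
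\[
J(q,z)=e^{-\delta q/z}\sum_{d\ge0}q^{d+\xi/z}\frac{\prod_{a=1}^{2d}(2\xi+\ell+az)}{\prod_j\prod_{a=1}^d(\xi+e_j+az)} .
\]
For $b\in H(C)$, integration along the fibers by residues gives
\[
\int_Y J(q,-1)\,\hG_Y\,\pi^*b=e^{\delta q}\int_C\hG_C\,b\,\sum\Res_s\frac{\prod_j\Gamma(s+e_j)}{\Gamma(2s+\ell)}\,q^{-s},
\]
where the sum is over all poles. By the duplication formula this sum is a constant multiple of a Meijer function $G^{m+2,0}_{2,m+2}(4q)$. As $q\to+\infty$ that function is $\exp(-m(4q)^{1/m})$ times a factor of polynomial growth \cite[\S5.7]{Luk}. The estimate is locally uniform in the parameters, so it also holds for nilpotent $e_j$ and $\ell$.

For $v\in N$ the section $s_0(v)$ is ambient. Up to factors of polynomial growth, its coordinates are the above integrals and their derivatives at $q=z^{-m}$. Hence $h_v(0)\le-u_0$, and $N$ is the first step of the flag at $\theta=0$. This proves the case $m=1$.

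Let $m=3$. The monodromy of $J$ in $q$ shows that $N(j)$ is the first step at $\theta=-2\pi j/3$. It remains the first step while $|\theta+2\pi j/3|<\pi/3$. So the first step at $-\pi/3$ is $N\oplus N(1)$. By \eqref{eq:pairing} the second step is the orthogonal of the first step at $-4\pi/3$, which is $N(2)$.
\end{proof}

\section{Blowups of codimension two}\label{sec:blowup}

\subsection{The statement}

\begin{theorem}\label{thm:blowup}
Let $\varphi\colon\tilde Y\to Y$ be the blowup of a smooth subvariety $Z$ of pure codimension~$2$, and assume that $Z$ is good. Then $\tilde Y$ is convergent, respectively good, if and only if $Y$ is. If they are good, then $\At(\tilde Y)=\At(Y)+\At(Z)$.
\end{theorem}

Let $\iota\colon Z\to Y$ be the inclusion, $j\colon E\to\tilde Y$ the exceptional divisor, and $\pi\colon E\to Z$ the projection. Let $\nu_1,\nu_2$ be the Chern roots of the normal bundle, and $\nu=\nu_1+\nu_2$. Put $Y'=Y\sqcup Z$, and write $(\alpha,\gamma)$ for $\varphi^*\alpha+j_*\pi^*\gamma\in H(\tilde Y)$. Fix an ample divisor class $p$ on $Y$ defined over $\kk$, and use the same letter for its pullbacks.

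\subsection{The formal decomposition}

Let $R$ be the ring of formal series in the Novikov variables $Q^d$ of $Y$ and in the even parameter $\tilde\tau$ of $\tilde Y$. We grade it by giving $Q^d$ weight $p\cdot d$ and the coordinates of $\tilde\tau$ weight $1$. Curve classes on $\tilde Y$ and $Z$ are recorded by their images in $Y$. The following is Iritani's theorem, with the variable $q$ of the exceptional line set equal to $1$.

\begin{theorem}[{\cite[Theorem~5.18 and \S5.8]{Ir23}, \cite[\S\S2--3]{Ir26}}]\label{thm:iritani}
There is a formal change of variables $\sigma\in H^{\mathrm{ev}}(Y')\otimes R$, with invertible Jacobian in $\tilde\tau$, and an isomorphism
\[
\Psi\colon H(\tilde Y)\otimes R[[z]]\to H(Y')\otimes R[[z]]
\]
which identifies the quantum connection of $\tilde Y$ in the directions of $\tilde\tau$, $Q$ and $z$ with the pullback by $\sigma$ of that of $Y'$. Their values at $Q=\tilde\tau=0$ have the form
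\begin{equation}\label{eq:initial}
\begin{aligned}
\sigma^\circ&=(\iota_*P_1,\ -1+\pi i\nu+P_2),\\
z^\mu\Psi_0z^{-\mu}(\alpha,\gamma)&=\bigl(\alpha+z\,\iota_*(P_3\iota^*\alpha+P_4\gamma),\ i\gamma+z(P_5\iota^*\alpha+P_6\gamma)\bigr).
\end{aligned}
\end{equation}
Here $P_1$ and $P_2\in H^{\ge4}(Z)$ are polynomials in the Chern classes of the normal bundle, and $P_3,\dots,P_6$ are power series in $z$ whose coefficients are such polynomials.
\end{theorem}

In \cite{Ir23} the center is connected; we remove this assumption after the next lemma. The uniqueness in the lemma is the reconstruction of \cite[\S5.8]{Ir23} and \cite{HYZZ}. Factorial bounds of the kind below are used in \cite{CI}. Call a series $\sum F_mz^m$ {\sf Gevrey} if $\|F_m\|\le C^{m+1}m!$ for some $C$. We use the $\ell^1$-norm on each graded part of $R$, and $\vartheta$ denotes the grading derivation.

\begin{lemma}\label{lem:recursion}
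Let $A,B$ be matrices over $R$ with $A_0$ nilpotent. Let $\Psi=\sum\Psi_{n,m}z^m$, with $\Psi_{n,m}$ of weight $n$, be an invertible matrix over $R[[z]]$ such that
\begin{equation}\label{eq:intertwine}
z\vartheta\Psi=\Psi A-B\Psi .
\end{equation}
Then $B$ and the weight zero part $\Psi_0$ determine $A$ and $\Psi$, by the recursion \eqref{eq:recursion}. If $\Psi_0$ is Gevrey and $\|B_n\|$ grows at most exponentially, then $\|A_n\|\le C^{n+1}$ and $\|\Psi_{n,m}\|\le C^{n+m+1}m!$ for some $C$. The same holds with $(A,B,\Psi)$ replaced by $(B,A,\Psi^{-1})$.
\end{lemma}

\begin{proof}
Put $\Phi=\Psi_0^{-1}\Psi$ and $B'=\Psi_0^{-1}B\Psi_0$. Then $B'_0=A_0$, and for $n\ge1$
\[
(nz+\ad A_0)\Phi_n=A_n+S_n,\qquad S_n=\sum_{0<a<n}\Phi_{n-a}A_a-\sum_{0<a\le n}B'_a\Phi_{n-a}.
\]
Choose $J$ with $(\ad A_0)^J=0$. Since $A_n$ does not depend on $z$, we get
\begin{equation}\label{eq:recursion}
\Phi_{n,m}=\sum_{l=1}^Jn^{-l}(-\ad A_0)^{l-1}S_{n,m+l},\qquad A_n=[A_0,\Phi_{n,0}]-S_{n,0}.
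\end{equation}

Suppose that $\|B'_{a,m}\|\le C^{a+m}m!$ for $a\ge1$. Put
\[
w_n(m)=(2C)^m\frac{(m+Jn)!}{(Jn)!},\qquad |F|_n=\sup_m\frac{\|F_m\|}{w_n(m)} .
\]
The weights increase with $n$. The inequality $l!\,(m-l+Jn)!\le(m+Jn)!$ gives $|B'_aF|_n\le2C^a|F|_n$. For $l\le J$ we also have $w_{n-1}(m+l)\le(2CJn)^lw_n(m)$. Put $f_0=1$ and $f_n=|\Phi_n|_n+\|A_n\|$. Then \eqref{eq:recursion} gives
\[
f_n\le C_1|S_n|_{n-1}\le C_1\Bigl(\sum_{0<a<n}f_af_{n-a}+2\sum_{0<a\le n}C^af_{n-a}\Bigr).
\]
So $\sum_{n\ge1}f_nt^n$ is majorized by the analytic solution of $f=C_1\bigl(f^2+2(1+f)Ct/(1-Ct)\bigr)$ with $f(0)=0$. Finally, $w_n(m)\le(2C)^m2^{m+Jn}m!$.
\end{proof}

In Theorem~\ref{thm:iritani}, equation \eqref{eq:intertwine} holds with
\[
A=(p+\vartheta\tilde\tau)\star_{\tilde\tau},\qquad B=(p+\vartheta\sigma)\star_\sigma .
\]
Here we may take either $(Q,\tilde\tau)$ or $(Q,\sigma-\sigma^\circ)$ as the graded coordinates that define $\vartheta$. The change of variables is recovered from $A\cdot1$ or $B\cdot1$.

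Now let $Z$ have several geometric components $Z_1,\dots,Z_r$. We blow them up one at a time and compose Iritani's isomorphisms, keeping a variable $q_a$ for each component. By homogeneity the composition is defined over $\CC((q_1^{-1}))\cdots((q_r^{-1}))$. At $Q=\tilde\tau=0$ the $a$-th isomorphism is evaluated on the locus where the only nonzero variables are the $q_b$ with $b\le a$ and insertions supported on the $Z_b$ with $b>a$. On this locus $A$ and $B$ are cup products with classes pulled back from the previous variety, plus quantum corrections supported on the exceptional divisors $E_b$ with $b<a$. These divisors are disjoint from $Z_a$, so the initial value \eqref{eq:initial} for $Z_a$ intertwines $A$ and $B$. By uniqueness the $a$-th isomorphism is constant on this locus, and its change of variables is a translation. Hence the composition has the initial values \eqref{eq:initial}, rescaled by $q_a$ on $Z_a$. By \eqref{eq:recursion} all its coefficients are then Laurent polynomials in the $q_a$. Setting $q_a=1$ gives Theorem~\ref{thm:iritani} for $Z$.

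\subsection{The proof}

At $Q=\tilde\tau=0$ the connection of $Y'$ in the direction of $z$ is a sum of regular singular connections twisted by $1$ and $e^{1/z}$. So $\Psi_0$ is a formal solution of a linear system with the single level~$1$. Therefore it is Gevrey and $1$-summable in all but finitely many directions \cite{Bal}. Let $\Theta(z)$ be its sum in a direction close to $0$. It intertwines the two connections and is Gevrey asymptotic to $\Psi_0$ as $z\to+0$. It commutes with multiplication by $H^2(Y)$, because $\Psi_0$ does.

We use the notation \eqref{eq:M} for $\tilde Y$ with $\tau^\circ=0$, and the same notation with primes for $Y'$ with $\tau^\circ=\sigma^\circ$. Define an isomorphism $\rho\colon H(\tilde Y)\to H(Y')$ by $\Theta s_0(v)=s_0'(\rho v)$.

\begin{lemma}\label{lem:convergence}
The variety $\tilde Y$ is convergent if and only if $Y$ is. In that case, after the substitution $Q^d\mapsto Q^{p\cdot d}$, the map $\sigma$ is holomorphic for small $x=(Q,\tilde\tau)$, and $\Psi$ is Gevrey uniformly in $x$. For fixed $Q$, the map $\sigma$ restricts to a local isomorphism $T(\tilde Y)\to T(Y')$.
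\end{lemma}

\begin{proof}
If one of $\tilde Y$ and $Y'$ is convergent, we apply Lemma~\ref{lem:recursion} in its coordinates. The change of variables and $\Psi|_{z=0}$ converge, and so do their inverses. The operator $\Psi|_{z=0}$ conjugates $v\star$ to $(\partial_v\sigma)\star$, so the other quantum product converges as a series in $R$. For the first claim we may blow up one geometric component at a time. A curve class on $\tilde Y$ is then determined by its image in $Y$ and its anticanonical degree, and the latter is fixed by the dimension axiom. So no cancellation occurs in $R$, and the criterion of \S\ref{ss:connection} applies. The bound for $\Psi$ also comes from Lemma~\ref{lem:recursion}.

By \eqref{eq:initial}, $\sigma^\circ\in T(Y')$ and $\Psi_0$ identifies $T(\tilde Y)[[z]]$ with $T(Y')[[z]]$. Use the coordinates of $Y'$ and restrict to $\sigma\in T(Y')$. Then $B$ preserves $T(Y')$, so $A$ preserves $T(\tilde Y)$ by \eqref{eq:recursion}. Applying $A$ to $1$ gives $\tilde\tau\in T(\tilde Y)$. The two spaces have the same dimension.
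\end{proof}

\begin{lemma}\label{lem:comparison}
If $Y$ is convergent and $x$ is small, then $\rho$ identifies the Stokes flag of $\tilde Y$ at $(\tilde\tau+p\log Q,0)$ with that of $Y'$ at $(\sigma(x)+p\log Q,0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:M} the operator $M'\Theta M^{-1}$ takes $s(v)$ to $s'(\rho v)$. It is enough to show that it has an invertible limit as $z\to+0$. For small $c>0$ consider the truncated Laplace transform
\[
\Psi^c(x,z)=\frac1z\int_0^c\sum_{n,m}\Psi_{n,m}(x)\frac{\zeta^m}{m!}\,e^{-\zeta/z}d\zeta .
\]
It tends to $\Psi|_{z=0}$ and satisfies \eqref{eq:intertwine} up to $O(e^{-c/z})$, uniformly in $x$. Since $\Psi^c(0,z)$ and $\Theta(z)$ have the same Gevrey expansion, their difference is $O(e^{-c'/z})$ for some $0<c'\le c$.

Put $\Xi=M'^{-1}\Psi^cM$. By Lemma~\ref{lem:limit}, $(z\vartheta+\ad p)\Xi=O(e^{-(c-2\epsilon)/z})$ on a small polydisc. We invert $nz+\ad p$ on each Taylor component with $n\ge1$. On a smaller polydisc this gives $\Xi(x,z)-\Xi(0,z)=O(z^{-J}e^{-(c-2\epsilon)/z})$. Hence
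\[
\Psi^c-M'\Theta M^{-1}=O(z^{-J}e^{-(c'-4\epsilon)/z}),
\]
and we take $\epsilon<c'/4$.
\end{proof}

Let $\kappa\colon H(Z)\to H(\tilde Y)$ be induced by the functor $j_*\pi^*(-)\otimes\cO(E)$. By Orlov's formula $\varphi^*$ and $\kappa$ are algebraic isometries onto the summands of a semiorthogonal decomposition into admissible subspaces. The following computation is close to that of \cite{ShSh}.

\begin{lemma}\label{lem:rho}
We have $\rho(\varphi^*v)=(v,0)$, and the $H(Z)$-component of $\rho(\kappa w)$ is $-2\pi e^{\nu}w$.
\end{lemma}

\begin{proof}
Put $q=1/z$ and $z^{-c_1(Y)}z^\mu s_0=(\alpha(q),\gamma(q))$. Among contracted curves only the fibers of $\pi$ contribute to three-point invariants; their multiples do not, for reasons of dimension. The fibers are parametrized by $Z$. So the flatness equation, which is $q\partial_q=E\star$, reads
\begin{equation}\label{eq:kummer}
q\alpha'=-\iota_*\gamma,\qquad q\gamma'=\iota^*\alpha+(\nu+q)\gamma .
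\end{equation}
The solution attached to $u\in H(\tilde Y)$ is characterized by being $q^E\hat u+O(q^{1/2})$ as $q\to0$.

For a power series $f(s)$ with coefficients in $H(Z)$, the key formula for blowups gives
\begin{equation}\label{eq:key}
j_*f(E)=\Bigl(-\iota_*\Res_0\frac{f(s)}{(s-\nu_1)(s-\nu_2)},\ \Res_0\frac{sf(s)}{(s-\nu_1)(s-\nu_2)}\Bigr),
\end{equation}
where $\Res_0$ is the sum of the residues near $s=0$. Put $\Gamma_\nu=\Gamma(1+\nu_1)\Gamma(1+\nu_2)$. The formula for the tangent bundle of a blowup gives
\[
\hG_{\tilde Y}=\varphi^*\hG_Y\cdot\Gamma(1+E)\Gamma(1+\nu_1-E)\Gamma(1+\nu_2-E)/\Gamma_\nu ,
\]
where terms divisible by $E$ are read as pushforwards from $E$. Consider the function
\[
g(s)=q^s\,\Gamma(1+s)\Gamma(\nu_1-s)\Gamma(\nu_2-s),\qquad (s-\nu_1)(s-\nu_2)g(s)=qs\,g(s-1).
\]

For $v\in H(Y)$ put $b=\iota^*\hat v/\Gamma_\nu$ and
\[
\alpha=\hat v+\iota_*\Bigl(\frac b{2\pi i}\int g(s)\frac{ds}s\Bigr),\qquad \gamma=-\frac b{2\pi i}\int g(s)\,ds,
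\]
with integrals taken upwards along $\mathrm{Re}\,s=-1/2$. Shifting the contour by $1$ and using $\iota^*\iota_*=\nu_1\nu_2$, we see that this solves \eqref{eq:kummer}; the residue of $qg(s-1)$ at $s=0$ cancels the term $\iota^*\hat v$. Moving the contour to $\mathrm{Re}\,s=1/2$ and using \eqref{eq:key}, we see that it is the solution attached to $\varphi^*v$. As $q\to+\infty$ it tends to $(\hat v,0)$.

Next, $\kappa w=j_*\bigl(\pi^*w\cdot(e^E-1)/E\bigr)$. In the same way, the solution attached to $\kappa w$ is
\[
\alpha=-\iota_*\Bigl(\hat w\sum\Res_s\,(e^{2\pi is}-1)\frac{g(s)}s\Bigr),\qquad \gamma=\hat w\sum\Res_s\,(e^{2\pi is}-1)g(s),
\]
with sums over all poles. By the reflection formula and \cite[\S5.7]{Luk},
\[
\gamma=2\pi i\,\hat w\,G^{2,0}_{1,2}\bigl(e^{\pi i}q\,\big|\,0;\nu_1,\nu_2\bigr)=2\pi i\,\hat w\,e^{\pi i\nu}q^\nu e^q\bigl(1+O(1/q)\bigr),\qquad q\to+\infty .
\]
Integrating the first equation of \eqref{eq:kummer} gives $\alpha=O(q^{-1/2}e^q)$.

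On the other hand, by \eqref{eq:initial} the same normalization turns $s'_0(v',w')$ into
\[
\bigl((1+O(1/q))\,\hat v',\ e^{-\pi i\nu}q^\nu e^q(1+O(1/q))\,\hat w'\bigr),
\]
and turns $\Theta$ into $\mathrm{diag}(1,i)+O(1/q)$. Comparing the leading terms proves both formulas.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:blowup}}]
Convergence is Lemma~\ref{lem:convergence}. By the same lemma we can choose a small $x$ for which the parameters of $\tilde Y$, $Y$ and $Z$ are all generic at $\theta=0$. By \eqref{eq:initial} the eigenvalues for $Y$ are close to $0$ and those for $Z$ are close to $-1$. By Lemmas~\ref{lem:comparison} and~\ref{lem:rho}, the Stokes flag of $\tilde Y$ therefore consists of the spaces
\[
\varphi^*F_a(Y)\qquad\text{and}\qquad\varphi^*H(Y)\oplus\kappa\bigl(e^{-\nu}F_b(Z)\bigr).
\]
The theorem now follows from \S\ref{ss:admissible} and Lemma~\ref{lem:walls}.
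\end{proof}

\section{An obstruction to rationality}\label{sec:surfaces}

\subsection{The statement}

Let $U$ be an atom of a good variety $Y$, and let $r(U)$ be the rank of $U\cap\Lambda(Y)^{\Gal}$. We say that $U$ is {\sf realized} over a field extension $\kk'/\kk$ if every class in this lattice comes from $K_0(Y_{\kk'})$. Let $\Am(U)\subset\Br(\kk)$ be the group of classes which vanish over every such $\kk'$. This is a variant of the Amitsur group, cf.\ \cite{ESS}.

We call $U$ {\sf marked} if it contains no odd cohomology and
\begin{itemize}
\item either $r(U)=1$ and $\dim U$ is divisible by $3$,
\item or $r(U)=2$ and the multiplicity of $-1$ as an eigenvalue of the Serre operator of $(U,\chi)$ is a positive multiple of $3$.
\end{itemize}
If $U$ is marked and $\Am(U)$ has order $2$, let $I(U)$ be its generator. Otherwise put $I(U)=0$. This depends only on the isomorphism class of $U$. Let $I(Y)\in\Br(\kk)$ be the sum of $I(U)$ over the atoms of $Y$.

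\begin{theorem}\label{thm:obstruction}
Let $Y$ be a surface or a $\kk$-rational fourfold. Then $Y$ is good and $I(Y)=0$. Moreover, every atom $U$ of $Y$ has the following properties.
\begin{enumerate}
\item[(a)] If $r(U)=1$, then $U\cap\Lambda(Y)$ has an orthonormal basis which is one Galois orbit and spans~$U$.
\item[(b)] If $r(U)=2$, $\dim U=4$, and $U$ has no odd part, then $\Gal$ acts on $U$ through a group of order at most $2$.
\item[(c)] If $r(U)\ge3$, then $\chi(v,v)<0$ for some $v\in U\cap\Lambda(Y)$.
\end{enumerate}
\end{theorem}

\subsection{Geometrically rational surfaces}

Every complex surface is convergent. Indeed, this holds for $\PP^2$, for $C\times\PP^1$ with $C$ irrational, and for surfaces with nef canonical class, which have no quantum corrections. Then Theorem~\ref{thm:blowup} applies. The same theorem over $\bkk$ shows that a rational surface is good over $\bkk$, with all atoms isomorphic to that of a point. Any Stokes flag is refined by a generic one. Hence each piece of any Stokes flag of a rational surface is spanned by its intersection with $\Lambda$, and this lattice has a semiorthogonal basis of classes with $\chi(e,e)=1$.

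Let $\Sigma$ be a connected surface over $\kk$ with field of constants $F$. In this subsection we assume that its geometric component $\bar\Sigma$ is rational. A Stokes flag of $\Sigma$ at $\tau\in T(\Sigma)$ is the sum of the conjugates of a flag in $H(\bar\Sigma)$, and the latter is stable under $\Gal_F=\Gal(\bkk/F)$. A {\sf block} is a subspace with an orthonormal basis in $\Lambda$ which is one Galois orbit.

\begin{lemma}\label{lem:blocks}
A piece of such a flag in $H(\bar\Sigma)$ whose invariant part has dimension $1$ is a block. If $\{e_a\}$ and $\{f_b\}$ are bases of blocks and $\chi(f_b,e_a)=0$ for all $a,b$, then $\chi(e_a,f_b)$ does not depend on $a$ and $b$.
\end{lemma}

\begin{proof}
The nontrivial isotypic components of $H(\bar\Sigma)$ lie in $K^\perp\subset H^2$. For $u\in K^\perp$ we have $\chi(u,v)=\chi(v,u)=-u\cdot c_1(v)$. Applied to $u=e_a-e_{a'}$ and $u=f_b-f_{b'}$, this gives the second claim. It also shows that $\chi$ is symmetric on the piece, so its semiorthogonal basis is orthonormal and is permuted up to sign. If a basis vector $e$ were conjugate to $-e$, it would lie in $K^\perp$ and satisfy $e^2=-1$, contradicting $e^2\equiv K\cdot e\bmod2$. So the signs can be chosen compatibly, and there is only one orbit.
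\end{proof}

For $\cL\in\Pic(\bar\Sigma)$ let $F_\cL\supset F$ be the fixed field of its stabilizer, and let $\delta(\cL)\in\Br(F_\cL)$ be the obstruction to its descent. A block of line bundles is admissible, because $\cL^\vee\boxtimes\cL$ descends to $F_\cL$. Below, $\cor$ denotes corestriction to $\kk$.

\begin{lemma}\label{lem:amitsur}
Assume that $\Sigma$ is good, and let $U$ be an atom of $\Sigma$.
\begin{enumerate}
\item[(a)] $\Am(U)\subset\cor\delta\bigl(\Pic(\bar\Sigma)^{\Gal_F}\bigr)$.
\item[(b)] If $v\in U\cap\Lambda(\bar\Sigma)^{\Gal_F}$, then $\cor\delta(\det v)\in\Am(U)$.
\item[(c)] If $U$ is the block spanned by the conjugates of $\cL$, then $\Am(U)=\langle\cor\delta(\cL)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over the function field $\kk'$ of the Weil restriction $R_{F/\kk}\Sigma$, the surface has an $F\otimes\kk'$-point. So all invariant line bundles descend, and $U$ is realized. The kernel of $\Br(\kk)\to\Br(\kk')$ consists of the obstructions of invariant line bundles on the Weil restriction, which gives (a). Part (b) follows by taking determinants.

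In (c), if $U$ is realized over $\kk'$, we apply the projector onto $\cL$ and take the determinant. This shows that $\delta(\cL)$ vanishes over $F_\cL\otimes\kk'$. Conversely, $U$ is realized over the function field of the Weil restriction of a Severi--Brauer variety of $\delta(\cL)$. The Brauer kernel of this field is generated by $\cor\delta(\cL)$.
\end{proof}

\subsection{The proof}

The assertions of Theorem~\ref{thm:obstruction} hold for the spectrum of a finite extension of $\kk$, whose atom is realized over $\kk$. So for surfaces Theorem~\ref{thm:blowup} reduces us to a minimal connected surface $\Sigma$. Let $F$ be its field of constants. Either $K_\Sigma$ is nef, or $\Sigma$ is a conic bundle $\pi\colon\Sigma\to C$ of Picard number $2$, or it is a del Pezzo surface of Picard number $1$. A minimal conic bundle over a curve of genus $0$ has $n=0$ or $n\ge4$ singular geometric fibers \cite{Isk}. We describe flags on one geometric component. For a conic bundle, Lemma~\ref{lem:quadric} gives generic flags refining the admissible flag with pieces $N$ and $N'={}^\perp N$. Each of these has a $2$-dimensional invariant part.

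\smallskip\noindent\emph{Nef canonical class.} There is only one eigenvalue, so $H(\Sigma)$ is the only atom. It has $r\ge3$ and is not marked. The class $\cO-a\cO_x$, where $x$ is a point and $a\gg0$, satisfies (c).

\smallskip\noindent\emph{Conic bundles over irrational curves.} All rational curves lie in fibers, so the class $p$ of a fiber acts by cup product for all $\tau$. As $T(\Sigma)$ is free of rank $2$ over $\CC[p]/(p^2)$, there are at most two eigenvalues. So the atoms are $N$ and $N'$. Both contain odd cohomology and are not marked.

\smallskip\noindent\emph{Conic bundles over conics, $n\ge4$.} Let $f$ be a smooth geometric fiber. The invariant class $\cO_f(1)\in N'$ lies in the kernel of the symmetrization of $\chi$ on $N'$. Suppose that $N'$ splits into two pieces. By Lemma~\ref{lem:blocks} they are blocks, of sizes $n_1$ and $n_2$, with a constant pairing $c$. The quadratic form on the invariant part is $n_1x^2+n_1n_2cxy+n_2y^2$. It is degenerate, so $n_1n_2c^2=4$. This contradicts $n_1+n_2=n+2\ge6$. Hence $N'$ gives one atom.

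The quadratic form on $N$ is the square of the rank. So either $N$ gives one atom, or it splits into the lines spanned by $\cO(af)$ and $\cO((a+1)f)$ for some $a$. In both cases $\Sigma$ is good.

On the invariant parts of $N$ and $N'$ the quadratic form is degenerate, so the Serre operator has the double eigenvalue $-1$ there. On the other isotypic components it is the identity. Thus each of these atoms is marked if and only if $3$ divides $[F:\kk]$. We have $\Pic(\bar\Sigma)^{\Gal_F}=\ZZ K\oplus\ZZ f$, $\delta(K)=0$ and $\delta(f)=[C]$. By Lemma~\ref{lem:amitsur}, in the marked case $N'$ contributes $\cor[C]$ to $I(\Sigma)$, and so does $N$, whether it splits or not. The total is zero.

\smallskip\noindent\emph{Conic bundles over conics, $n=0$.} The group $\Gal_F$ acts trivially on $H(\bar\Sigma)$, so the generic flag is complete. We have $N'=N\otimes\cL$, where $\cL$ has degree $1$ on $f$. So the pieces are spanned by line bundles $\cO(af)$, $\cO((a+1)f)$, $\cL(bf)$ and $\cL((b+1)f)$, and $\Sigma$ is good. The surface is a product of conics or has a section, so all classes $\delta$ have order at most $2$. The four atoms are marked simultaneously, and the sum of their classes is $2\cor[C]=0$.

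\smallskip\noindent\emph{Del Pezzo surfaces of degree $d$.} Here $d\ne7$. By Gamma conjecture I for del Pezzo surfaces \cite{HKLY}, the first step of the flag at $\tau=0$, $\theta=0$ is spanned by $\cO$. In a nearby generic flag, the space ${}^\perp\cO$ of dimension $11-d$ is either one piece or a sum of two blocks.

In the second case we must check admissibility. Let the blocks have bases $e_1,\dots,e_{n_1}$ and $f_1,\dots,f_{n_2}$, of ranks $r_1$ and $r_2$, with $\chi(e_a,f_b)=c$. The class $u=\cO_x-\cO$ lies in ${}^\perp\cO$, and $\chi(v,u)=\operatorname{rk}v$ for $v\in{}^\perp\cO$. Hence $u=(r_1-n_2cr_2)\sum e_a+r_2\sum f_b$. Taking ranks gives an equation of Markov type, as in \cite{KN}:
\[
1+n_1r_1^2+n_2r_2^2=n_1n_2c\,r_1r_2 .
\]
We may assume that $r_1,r_2,c>0$. Up to sign, the mutations $e_a\mapsto e_a-c\sum f_b$ and $f_b\mapsto f_b-c\sum e_a$ replace $r_1$ or $r_2$ by the other root of this equation. They do not affect admissibility, since each keeps one of the blocks. So we may assume that $r_1+r_2$ is minimal.

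Put $x_j=r_j\sqrt{n_j}$ and $\lambda=c\sqrt{n_1n_2}$, so that $1+x_1^2+x_2^2=\lambda x_1x_2$. Then $\lambda^2$ is an integer greater than $4$. Say $x_1\le x_2$. Since $x_2$ is the smaller root of its equation, $(\lambda-2)x_1^2\le1$. Thus either $r_1=1$, or $\lambda^2=5$ and $(n_1,r_1,n_2,r_2)=(1,2,5,1)$. A class of rank $1$ with $\chi(e,e)=1$ is the class of a line bundle. So one block is admissible, and hence so is the other. Thus $\Sigma$ is good.

If $d\le6$, the invariant Picard group is $\ZZ K$, and all groups $\Am(U)$ vanish by Lemma~\ref{lem:amitsur}(a). If $d=9$, they are killed by $3$. If $d=8$, then $\bar\Sigma=\PP^1\times\PP^1$. By the K\"unneth formula the pieces at $\tau=0$ are $\langle\cO\rangle$, $\langle\cO(1,0),\cO(0,1)\rangle$ and $\langle\cO(1,1)\rangle$. This flag is generic because $\dim T(\Sigma)=3$. The last two atoms are marked simultaneously, and $\cor\delta(\cO(1,0))=\cor\delta(\cO(1,1))$. So $I(\Sigma)=0$ in all cases.

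\smallskip
Properties (a) and (c) can be read off from this list. An atom with $r=2$ and no odd part has dimension $[F:\kk]$ times $2$, $n+2\ge6$, or $11-d\neq4$. It equals $4$ only if $[F:\kk]=2$ and $\Gal_F$ acts trivially, which gives (b).

\smallskip\noindent\emph{Rational fourfolds.} By weak factorization \cite{AKMW}, $Y$ is linked to $\PP^4$ by blowups and blowdowns of smooth projective fourfolds with smooth centers defined over $\kk$. We may assume that all centers are surfaces. Indeed, for smooth $Z\subset Z'$, the blowup of the product of their ideals can be obtained in two ways: blow up $Z$ and then the strict transform of $Z'$, or blow up $Z'$ and then the preimage of $Z$. If $Z$ is a point and $Z'$ is a smooth curve through it, the three other centers are two curves and a plane. If $Z$ is a curve, there is a smooth surface $Z'\supset Z$ by \cite{KA}, and the three other centers are surfaces.

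By Theorem~\ref{thm:blowup}, $Y$ is good and
\[
\At(Y)+\sum\At(\Sigma_a)=\At(\PP^4)+\sum\At(\Sigma'_b)
\]
for some surfaces $\Sigma_a$ and $\Sigma_b'$. So $I(Y)=0$, and every atom of $Y$ is isomorphic to an atom of $\PP^4$ or of a surface. This proves Theorem~\ref{thm:obstruction}.\qed

\section{The norm equation}\label{sec:norm}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:norm}}]
Let $G$ be the binary quartic form obtained by homogenizing $P$. Its zeros are $\infty$ and the roots of $P$. The fourfold is birational to the smooth quadric bundle $W\to\PP^1$ defined by the form $\Nrd(x)-Gw^2$ on $(D\otimes\cO)\oplus\cO(-2)$. Suppose that $W$ is $\kk$-rational. Then Theorem~\ref{thm:obstruction} applies to it.

By Lemmas~\ref{lem:limit} and~\ref{lem:quadric}, the atoms of $W$ are the pieces of a refinement of the flag
\[
N\oplus N(1)\subset N(2)^\perp\subset H(W).
\]
By Kuznetsov's semiorthogonal decomposition of a quadric bundle \cite{Kuz}, the middle piece $V$ of this flag is identified with $K_0(\PP^1_\bkk,\mathscr{C}_0)\otimes\CC$, where $\mathscr{C}_0$ is the sheaf of even Clifford algebras. The identification respects $\chi$, the Galois action, and the classes coming from any extension of $\kk$.

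The Clifford algebra of $\Nrd$ is $\mathrm{Mat}_2(D)$, and its even part is the diagonal. Hence
\[
\mathscr{C}_0\cong D\otimes\cR,\qquad \cR=\begin{pmatrix}\cO&\cO(-2)\\ \cO(-2)&\cO\end{pmatrix},
\]
where the off-diagonal entries are multiplied by means of $G$. Modules over $\cR$ are sheaves on the square root stack of $\PP^1$ at the zeros of $G$. Over $\bkk$ their Grothendieck group has a basis $\cO,\cO(1),S_1,\dots,S_4$, where $S_j$ is the simple quotient of $\cO$ at the $j$-th stacky point \cite{GL}. For $v=a\,\cO+b\,\cO(1)+\sum c_jS_j$ we have
\begin{equation}\label{eq:tubular}
\chi(v,v)=(a+b)^2+(a+b)\sum c_j+\sum c_j^2=\sum_{j=1}^4\Bigl(c_j+\frac{a+b}2\Bigr)^2\ \ge0 .
\end{equation}
The Galois group permutes the $S_j$ as it permutes the zeros of $G$.

Thus the nontrivial part of the Galois representation $\Lambda(W)\otimes\QQ$ is the standard $2$-dimensional representation of the Galois group of $P$. It is irreducible, so it lies in a single atom $U\subset V$, and $\dim U=r(U)+2$. The action on all other atoms is trivial, so they are not marked. By \eqref{eq:tubular} and Theorem~\ref{thm:obstruction}(b),(c) we have $r(U)=1$. So $U$ is marked. By Theorem~\ref{thm:obstruction}(a) its invariant lattice is generated by a class $v$ with $\chi(v,v)=3$.

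Being invariant, $v$ is the class of a complex $\mathscr{F}$ of $\cR$-modules defined over $\kk$. So $U$ is realized over every extension which splits $D$. Conversely, suppose that $v$ corresponds to a complex $\mathscr{G}$ of $D\otimes\cR$-modules over $\kk'$. Then $\mathrm{RHom}_\cR(\mathscr{F}_{\kk'},\mathscr{G})$ is a complex of $D_{\kk'}$-modules. Its Euler characteristic over $\kk'$ is $2\chi(v,v)=6$. This is not divisible by $4$, so $D_{\kk'}$ is split.

Therefore $\Am(U)=\{0,[D]\}$ and $I(W)=[D]\ne0$, contradicting Theorem~\ref{thm:obstruction}.
\end{proof}

This also completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Application to stable rationality}\label{sec:stable}

The following argument adapts the one for Ch\^atelet surfaces in \cite{BCSS}.

\begin{proposition}
The fourfolds of Proposition~\textup{\ref{prop:dichotomy}(a)} are stably $\kk$-rational and not $\kk$-rational. Such fourfolds exist over $\QQ$.
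\end{proposition}

\begin{proof}
They are irrational by Theorem~\ref{thm:main}. Let $W^\circ$ be the fourfold $\Nrd(x)=P(t)$. Rescaling $t$ and $x$, we make $P$ monic. Let $L_3=\kk(\theta)$ with $P(\theta)=0$, and put
\[
T=\{(u,t)\in(D\otimes L_3)\times\mathbb{A}^1\mid\Nrd(u)=t-\theta\}.
\]
Write $u=x+u'$ with $x\in D$ and $u'\in D\theta\oplus D\theta^2$. The condition $\Nrd(u)+\theta\in\kk$ amounts to two affine linear equations in $x$, which are independent for general $u'$. So $T$ is rational.

Over $\kk(T)$ the element $P(t)=N_{L_3/\kk}(t-\theta)$ is a reduced norm, by the norm principle. The element $P(t)/(t-\theta)$ is a norm from the quadratic extension of $L_3(t)$ generated by $\sqrt{\operatorname{disc}P}$, which splits $D$. So over $\kk(W^\circ)$ the element $t-\theta$ is a reduced norm from $D\otimes L_3$. The generic fibers of $W^\circ\times_{\mathbb{A}^1}T$ over $T$ and over $W^\circ$ are thus a quadric and a Weil restriction of a quadric, each with a point. Both are rational, so $W^\circ$ is stably rational.

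For an example, take the pencil \eqref{eq:hyperplane} over $\QQ$ with
\[
A=\mathrm{diag}(1,3,-t),\qquad B=\mathrm{diag}(2-t,0,t),\qquad c=(5t-2)/12,\qquad d=0 .
\]
Then $G=(t-2)(t^3-2)$ is separable, so by biduality the base locus $X$ is a smooth fourfold. It contains the rational point $x_0$. At a root $\theta$ of $G$ the conic has class $(-3,\theta)=(-3,2)$. This class is nonzero over $\QQ$, hence also over $\QQ(\sqrt[3]2)$, and it is split by the Galois closure of $\QQ(\sqrt[3]2)$.
\end{proof}

\end{document}
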